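\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
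\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A quotient branching law]{A quotient branching law for $p$-adic orthogonal, unitary and general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(G,H)$ be a Gan--Gross--Prasad pair of orthogonal or unitary groups over a $p$-adic field. We determine the multiplicity of an arbitrary irreducible smooth representation of $H$ as a quotient of an arbitrary irreducible smooth representation of $G$. It equals one if and only if the classical parts of the two cuspidal supports form a distinguished pair and two explicit quadratic maps, built from Kato's parameters of the representations, have dense image.

For $(\GL_{n+1},\GL_n)$ the criterion becomes a marriage condition on the two Langlands multisegments.
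\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of characteristic zero. Let $(G,H)$ be one of the pairs $(\GL_{n+1},\GL_n)$, $({\rm O}_{n+1},{\rm O}_n)$, $({\rm U}_{n+1},{\rm U}_n)$ over $F$. For irreducible representations $\pi$ of $G$ and $\pi'$ of $H$, the space $\Hom_H(\pi,\pi')$ has dimension $0$ or $1$ by \cite{agrs}. The quotient branching problem asks which of the two occurs.

For general linear groups, Qadri \cite{qa} lists the non-generic $\pi$ that have a Steinberg quotient, and asks what happens for orthogonal groups. Chan settled the representations of $\GL_n$ of Arthur type in \cite{ch1} and all irreducible ones in \cite{ch2}. His criterion asks for two sequences of derivatives which lead from $\pi$ and $\pi'$ to a common representation and satisfy a commutation condition. Pattanayak \cite{pa} turned it into an algorithm.

For orthogonal and unitary groups, the answer for tempered representations is the Gan--Gross--Prasad conjecture \cite{ggp1}, proved in \cite{wa,bp} and extended to generic $L$-packets in \cite{mw,gi}. For $L$-packets of Arthur type, \cite{ggp2} proposes a condition called relevance. Chen, Chong and Wang \cite{ccw} recently showed that it is sufficient but not always necessary. To our knowledge, the literature contains no criterion for arbitrary irreducible representations of these groups. In this paper we give one.

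We now state the main results. Let $E$ be $F$ or a quadratic extension of $F$, with conjugation $c$, and put $\nu=|\det|_E$. Let $G$ and $H$ be the full isometry groups of Hermitian spaces $\cV\supset\cW$ of codimension one. Put
\[ m(\pi,\pi')=\dim\Hom_H(\pi^\vee,\pi'). \]
We use the same symbol for Bessel multiplicities in any odd codimension. For a cuspidal representation $\rho$ of $\GL_k(E)$, put $\theta\rho=(\rho^c)^\vee$. In the cuspidal data of $H$ we always record $\rho^c$ in place of $\rho$.

Suppose that $\pi$ is a subquotient of $\rho_1\times\cdots\times\rho_r\rtimes\sigma$ with all factors cuspidal, and define $\sigma'$ from $\pi'$ in the same way. The number $m(\sigma,\sigma')$ is known from the tempered case. Assume that it is $1$. For each $\rho=\theta\rho$ there is then a unique $\kappa=\kappa(\rho)\in\frac12\mathbb Z$ such that $\nu^{\kappa}\rho\rtimes\sigma$ and $\nu^{1/2-\kappa}\rho\rtimes\sigma'$ are both reducible (Lemma \ref{points}).

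Let $V=\bigoplus_\rho V_\rho$ be the complex graded space with one basis vector for each of $\rho_1,\theta\rho_1,\dots,\rho_r,\theta\rho_r$. Give it a symplectic form which pairs $V_\rho$ with $V_{\theta\rho}$. Following Kato \cite{ka}, the representation $\pi$ is classified by its \emph{exotic parameter} (Definition \ref{param}). This is a pair $(x,g)$, up to graded isometry, where
\[ x \text{ is self-adjoint},\qquad xV_\rho\subset V_{\nu\rho},\qquad g=(g_\rho)\in\bigoplus_{\rho=\theta\rho}V_{\nu^{\kappa}\rho}. \]
Concretely, it is a multisegment in which some segments are marked. Similarly, $\pi'$ has a parameter $(y,h)$ on a space $W$, with $h_\rho\in W_{\nu^{1/2-\kappa}\rho}$.

Let $Y$ be the space of linear maps $a:V\to W$ with $aV_\rho\subset W_{\nu^{-1/2}\rho}$, and write $a^\dagger$ for the adjoint. Define
\begin{align*}
N&=\Big\{a\in Y:\ ya-ax=\sum_\rho\la\,\cdot\,,g_\rho\ra h_\rho\Big\},\\
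\Lambda_V&=\Big\{(\xi,v):\ x\xi-\xi x=\sum_\rho\big(\la\,\cdot\,,g_\rho\ra v_\rho+\la\,\cdot\,,v_\rho\ra g_\rho\big)\Big\}.
\end{align*}
Here $\xi$ is self-adjoint with $\xi V_\rho\subset V_{\nu^{-1}\rho}$, and $v_\rho\in V_{\nu^{-\kappa}\rho}$. Define $\Lambda_W$ from $(y,h)$ in the same way. We have two quadratic maps
\[ \mu_V:N\to\Lambda_V,\quad a\mapsto(a^\dagger a,\,a^\dagger h),\qquad\qquad \mu_W:N\to\Lambda_W,\quad a\mapsto(aa^\dagger,\,ag). \]

\begin{theorem}\label{main}
Let $\pi$ and $\pi'$ be irreducible smooth representations of a pair of orthogonal or unitary groups, in any odd codimension. Then $m(\pi,\pi')=1$ if and only if $m(\sigma,\sigma')=1$, the affine space $N$ is non-empty, and both $\mu_V$ and $\mu_W$ have dense image.
\end{theorem}

\begin{remark}
Thus one solves a system of linear equations and computes the ranks of two differentials at a general solution. The outcome depends only on the marked multisegments. It does not depend on $F$, on the sizes of the $\rho$, or on whether the groups are orthogonal or unitary. We do not ask that the pair $(\mu_V,\mu_W)$ have dense image in the product.
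\end{remark}

\begin{example}
Take the split pair $({\rm O}_3,{\rm O}_2)$, with the cuspidal supports of the trivial representations. Then $x=y=0$. The Steinberg and trivial representations of ${\rm O}_3$ have $g\ne0$ and $g=0$ respectively. The characters $1$ and $\det$ of ${\rm O}_2$ have $h\neq0$ and $h=0$ respectively. If $g$ and $h$ are both non-zero, then $N$ is empty. If both vanish, then $\mu_V=0$ although $\Lambda_V\ne0$. The other two pairs satisfy the criterion, as they should.
\end{example}

For general linear groups the criterion is combinatorial. Let $Q(\mathfrak m)$ be the Langlands quotient attached to a multisegment $\mathfrak m$. Write $[\nu^{a'}\rho,\nu^{b'}\rho]<[\nu^a\rho,\nu^b\rho]$ if $a'<a$ and $b'<b$.

\begin{definition}\label{sep}
We say that $\mathfrak n$ \emph{separates} $\mathfrak m$ if the following holds for every cuspidal $\rho$ and every $k\geq1$. Let $\Delta_1,\dots,\Delta_k$ be distinct members of $\mathfrak m$ containing $\nu^{1/2}\rho$. Let $\Delta'_1,\dots,\Delta'_k$ be distinct members of $\mathfrak m$ containing $\nu^{-1/2}\rho$, with $\Delta'_r<\Delta_r$ for all $r$. Then at least $k$ members $\Gamma$ of $\mathfrak n$ contain $\rho$ and satisfy $\Delta'_r<\Gamma<\Delta_s$ for some $r$ and $s$. Members are counted with multiplicity, and the two lists may overlap.
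\end{definition}

\begin{theorem}\label{gl}
Let $Q(\mathfrak m)$ and $Q(\mathfrak n)$ be irreducible representations of $\GL_{n+1}(F)$ and $\GL_n(F)$. Then $\Hom_{\GL_n(F)}(Q(\mathfrak m),Q(\mathfrak n))\neq0$ if and only if each of $\mathfrak m$ and $\mathfrak n$ separates the other.
\end{theorem}

\begin{remark}
Suppose that $\mathfrak n$ is a single segment $\Gamma$. Then every linked pair in $\mathfrak m$ must satisfy $\Delta'<\Gamma<\Delta$. Comparing ranks, either $Q(\mathfrak m)$ is generic, or $\Gamma$ consists of characters and $\mathfrak m$ consists of two juxtaposed segments. This recovers the lists in \cite{qa}. The proof of Theorem \ref{gl} uses neither \cite{ch2} nor the endoscopic classification.
\end{remark}

\begin{remark}
The proof of Theorem \ref{main} has two parts. We first show that a two-step filtration of Jacquet modules determines the Bessel module, which can therefore be replaced by a sheaf on the space of parameters. We then determine its simple quotients. Dense image is sufficient by a specialization argument. A non-zero multiplicity forces certain rank inequalities, by an Euler class computation. The key point is that these inequalities, taken on both sides together, force dense image.

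The filtration comes from \cite{ggp1,mw} and is the analogue of the one of Chan \cite{ch1} used in \cite{qa}. Induction on an extreme segment is also used in \cite{ch1}. The maps $\mu_V$ and $\mu_W$ are modelled on Yun's description of relevance by correlators \cite[Section 4]{ggp2}. That such modules should come from a dual moment map is predicted in \cite{bzsv}; see \cite{sh} for the case of $\GL_{2n}/{\rm Sp}_{2n}$.
\end{remark}

\subsection*{Organization of the Paper}
Section \ref{prelim} collects the results that we quote. Sections \ref{padic} and \ref{geom} establish the same filtration for the Bessel module and for a geometric module, and Section \ref{compare} identifies the two. Section \ref{linear} contains the linear algebra. We prove Theorem \ref{main} in Section \ref{pfmain} and Theorem \ref{gl} in Section \ref{pfgl}.

\section{Preliminaries}\label{prelim}

\subsection{Basic Notations}
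Let $\cV$ and $\cW$ vary in the Witt towers of the two given spaces. Let $\cS=\cS_{\cV,\cW}$ be the representation of $G\times H$ compactly induced from the generic character of the Bessel subgroup \cite[Section 12]{ggp1}. Then $m(\pi,\pi')=\dim\Hom(\cS,\pi\boxtimes\pi')$. In codimension one, $\cS=C_c^\infty(G)$. We fix $\sigma$ and $\sigma'$. We have $m(\sigma,\sigma')\le1$ by \cite{agrs} and \cite[Section 15]{ggp1}.

A \emph{letter} is an element of $I_V\sqcup I_W$, where $I_V$ and $I_W$ are two copies of the set of cuspidal representations of the groups $\GL_k(E)$. We call the two copies \emph{sides}. For a letter $i$, let $si$ be the letter $\nu^{-1/2}i$ on the other side. Note that $s^2i\neq i$.

A cuspidal support for $G\times H$ is a finite multiset $d$ of $\theta$-orbits of letters. A \emph{word} of type $d$ is a pair of sequences of letters, one on each side, whose orbits make up $d$. A product $\fW$ of two groups of signed permutations acts transitively on these words.

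\subsection{Reducibility Points}
For $\rho=\theta\rho$, let $\alpha,\alpha'\ge0$ be the points at which $\nu^\alpha\rho\rtimes\sigma$ and $\nu^{\alpha'}\rho\rtimes\sigma'$ reduce. The following lemma is our only use of the local Langlands correspondence for classical groups. Compare \cite[Theorem 7.7]{ggp2}.

\begin{lemma}\label{points}
Suppose that $m(\sigma,\sigma')=1$. Then $\alpha,\alpha'\in\frac12\mathbb Z$ and $|\alpha-\alpha'|=\frac12$. If $\alpha>0$, the square integrable constituent $\delta$ of $\nu^\alpha\rho\rtimes\sigma$ has $m(\delta,\sigma')=1$ if and only if $\alpha>\alpha'$. The same holds with the sides exchanged.
\end{lemma}

\begin{proof}
By \cite{moe}, $2\alpha$ and $2\alpha'$ are integers of opposite parity. The parameter of $\sigma$ contains $\rho\otimes S_a$ exactly for the positive $a$ among $2\alpha-1,2\alpha-3,\dots$. Its character alternates on these summands, with the convention that the value on $\rho\otimes S_0$ is $1$. One obtains $\delta$ by replacing $S_{2\alpha-1}$ with $S_{2\alpha+1}$ and keeping the character.

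By \cite{wa,bp}, and \cite[Section 5]{ag} for full orthogonal groups, a tempered pair has multiplicity one exactly when its characters are given by the root numbers of \cite{ggp1}. The prescribed values on $\rho\otimes S_a$ and $\rho\otimes S_{a+2}$ differ exactly when $\rho\otimes S_{a+1}$ occurs in the parameter of $\sigma'$. When it does not occur, exchanging these two summands does not affect the prescription for $\sigma'$. So alternation gives $\alpha'\ge\alpha-\frac12$, and by symmetry $\alpha\ge\alpha'-\frac12$. Also, $m(\delta,\sigma')=1$ exactly when $\rho\otimes S_{2\alpha}$ does not occur for $\sigma'$, that is, when $\alpha'<\alpha$.
\end{proof}

Hence $\kappa=\alpha$ if $\alpha>\alpha'$, and $\kappa=-\alpha$ otherwise. We call the letters $\nu^\kappa\rho\in I_V$ and $\nu^{1/2-\kappa}\rho\in I_W$ \emph{marked}.

\subsection{Completed Hecke Algebras}
For a word $w$, let $e(w)$ be the functor which takes the generalized $w$-component of the Jacquet module. Unramified twists of the letters give it an action of $\cO=\C[[t_1,\dots,t_{|d|}]]$. The endomorphism algebra $R_d$ of $\bigoplus_we(w)$ describes the Bernstein component completed at $d$. It is the completed tensor product of the algebras of the two sides.

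Let $s_k$ be a simple reflection of $\fW$, with root $\beta_k\in\cO$. Call $(w,k)$ \emph{reducible} if the corresponding induced representation of rank one, namely $\rho\times\rho'$, $\rho\rtimes\sigma$ or $\rho\rtimes\sigma'$, is reducible. Heiermann \cite{he1}, \cite[Annexes A and C]{he2} describes Bernstein components by extended affine Hecke algebras, whose generators are intertwining operators of rank one. After completion as in \cite{lu}, and after adjoining the invertible operators between distinct inertial classes, his result reads as follows.

\begin{itemize}
\item[(H1)] There are elements $\tau_ke(w)=e(s_kw)\tau_k$, coming from rank one, whose products along one reduced expression for each element of $\fW$ form an $\cO$-basis of $R_de(w)$.
\item[(H2)] If $s_kw=w$ and $(w,k)$ is irreducible, then $\tau_kf-s_k(f)\tau_k=\partial_kf$ for $f\in\cO e(w)$, where $\partial_k=\beta_k^{-1}(1-s_k)$. In all other cases $\tau_kf=s_k(f)\tau_k$. In those cases $\tau_k^2e(w)$ is a unit times $\beta_k$ if $s_kw\ne w$ and $(w,k)$ is reducible, and is a unit otherwise.
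\end{itemize}

The centre $Z_d=(\bigoplus_w\cO e(w))^{\fW}$ is a power series ring. Away from the root hyperplanes, $R_d$ is the crossed product $(\bigoplus_w\cO e(w))\rtimes\fW$; this will be visible in Lemma \ref{algebra}.

Let $\Res_i$ be the sum of the $e(w)$ over the words which begin with $i$ on the side of $i$. It takes $R_d$-modules to $\C[[t]]\otimes R_{d-i}$-modules, where tensor products are completed. Its left adjoint $\Ind_i$ is induction from the opposite parabolic subgroup. By (H1), $\Ind_i$ is the tensor product with a projective module.

\subsection{Sheaves on the Space of Parameters}\label{sheaves}
Assume that $m(\sigma,\sigma')=1$. We use $\ell$-adic sheaves on the reductions of our varieties modulo a large prime, and identify $\overline{\mathbb Q}_\ell$ with $\C$. For weights see \cite{bbd}. We write $e^\Phi$ for the Artin--Schreier sheaf of a function $\Phi$, and $\int$ for direct image with compact supports.

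Let $\bE=\bE_V\times\bE_W$ be the space of all $(x,g,y,h)$, and let $\bG$ be the group of graded isometries. For a word $w$, consider a point of $\bE$ together with graded isotropic flags of type $w$ in $V$ and $W$. We require the flags to be stable under $x$ and $y$, and their Lagrangian members to contain $g$ and $h$. Let $\cL_w$ be the direct image on $\bE$ of the constant sheaf on this variety, and put $\cL=\bigoplus_w\cL_w$.

The space $\bE$ is a product of spaces of representations of quivers of type $A$ and of fixed point sets in exotic nilpotent cones. By \cite{ka}, and \cite[Chapter 8]{cg} for type $A$, we have:
\begin{itemize}
\item[(K)] $\bG$ has finitely many orbits $O$ on $\bE$, the stabilizers are connected, and every $\IC(O)$ occurs in $\cL$ up to shift.
\end{itemize}
So the simple modules of $\Hom^*_{\bG}(\cL,\cL)$, completed in its grading, are the multiplicity spaces $S_O$ of the $\IC(O)$ in $\cL$. We call this completed algebra $R^\sharp_d$.

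We also need a Fourier dual picture. Put $U=V\oplus W$. Of the two marked letters attached to $\rho$, let $m$ be the one of exponent $\le0$. The other one is $\theta sm$. Let $\bE^\sharp$ be the space of pairs $(\xi,v)$ with $\xi$ self-adjoint, $\xi U_i\subset U_{s^2i}$ and $v\in\bigoplus_m(U_m\oplus U_{sm})$. Define $\cL^\sharp_w$ by the same conditions on flags. The Fourier transform in $\xi$ and in the spaces $U_{sm}$ carries $\cL^\sharp_w$ to a shift of $\cL_w$. So $R^\sharp_d$ is also the completion of $\Hom^*_\bG(\cL^\sharp,\cL^\sharp)$. It satisfies (H1) and (H2), with the same reducible pairs $(w,k)$, by the standard description of such convolution algebras \cite{vv,sa}. Here the $t_k$ are the Chern classes of the successive quotients of the flags.

\section{Filtration for Jacquet Modules}\label{padic}

We consider the following properties of a family of finitely generated modules $M_d$. A term with $d-i-j$ is zero if $j$ does not occur in $d$.

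\begin{itemize}
\item[(F1)] For every letter $i$ occurring in $d$, with $j=si$, there is an exact sequence $0\to A_i\to\Res_iM_d\to B_i\to0$ with
\[ A_i\cong\C[[t]]\otimes M_{d-i},\qquad B_i\cong\Ind_j\big(\C[[t,t']]/(t-t')\otimes M_{d-i-j}\big). \]
\item[(F2)] If $j=si$ occurs in $d$, the sequences for $i$ and $j$ can be chosen so that $\Res_iM_d$ is generated by $A_i$ and $\Res_iA_j$.
\item[(F3)] Suppose that $d$ lies on one side and $s_kw\neq w$. Then $\tau_k:e(w)M_d\to e(s_kw)M_d$ is surjective in the following two cases: $s_k$ exchanges letters $\nu\rho,\rho$ which stand in this order in $w$; or $s_k$ is the sign change and the last letter of $w$ is marked.
\end{itemize}

\begin{proposition}\label{filtp}
Every Bernstein component of $\cS$ is finitely generated. Its completions $M_d$ satisfy {\rm(F1)} and {\rm(F2)}, and $\dim M_0=m(\sigma,\sigma')$. If $m(\sigma,\sigma')=1$, they satisfy {\rm(F3)}.
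\end{proposition}

\begin{proof}
The value of $M_0$ is clear.

\textbf{Step 1.} Suppose that $\cV\supset\cW$ has codimension one. Let $P=L\sN\subset G$ be the stabilizer of an isotropic subspace $\cX$ of dimension $k$, with $L=\GL_k\times G_0$. For a representation $\tau$ of $\GL_k$ we have
\[ (r_P\cS\otimes\tau)_{\GL_k}=(\tau\rtimes C_c^\infty(G_0))|_H. \]
By \cite[Section 1.4]{mw} (see also \cite[Section 15]{ggp1}), this has a filtration with the following layers. The top layer is $\nu^{1/2}\tau\rtimes\cS_{\cV_0,\cW_0}$, obtained by restriction to the closed orbit of subspaces contained in $\cW$. The middle layers are parabolically induced from twists of the derivatives $\tau^{(l)}$ with $0<l<k$. The bottom layer is $\tau^{(k)}\otimes\cS_{\cV_0,\cW}$.

Take for $\tau$ the component $\Sigma$ of the Gelfand--Graev representation in the inertial class of $i^\vee$, where $i\in I_V$. The middle layers vanish, and $\Sigma^{(k)}$ is free of rank one over the ring of functions on the inertial class. This is (F1) for $i$, before completion.

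Now let $\cX,\cX^*\subset\cW$ be isotropic subspaces in duality, and let $\bar P=L\bar\sN$ be the stabilizer of $\cX^*$. A subscript $H$ denotes intersection with $H$. For $H$ we take Jacquet modules along $\bar P_H$. Integration over $\bar\sN/\bar\sN_H\cong\cX^*$ gives a surjection
\[ r_{\bar P_H}\cS=C_c^\infty(G/\bar\sN_H)\longrightarrow C_c^\infty(G/\bar\sN). \]
After pairing with $\Sigma$, the target is again $\nu^{1/2}\Sigma\rtimes\cS_{\cV_0,\cW_0}$, now induced on $G$. By Fourier transform on $\cX^*$, the kernel is compactly induced from a non-trivial character of $\cX^*$, whose stabilizer in $\GL_k$ is the mirabolic subgroup. On that subgroup, $\Sigma$ is the tensor product of $\Sigma^{(k)}$ with the compact induction of a generic character. So the kernel contributes $\Sigma^{(k)}\otimes\cS_{\cV,\cW_0}$. This is (F1) for letters in $I_W$, before completion.

\textbf{Step 2.} Call a character $\chi$ of $E^\times$ \emph{auxiliary} if its inertial class is not $\theta$-stable and is unrelated to those of all other letters in use. On components in which this class occurs once, $\Res_\chi$ is an equivalence which commutes with the functors attached to the other letters. We claim that, before completion, $\Res_\chi\cS$ is the tensor product of the ring of functions on the class with the module $\cS$ for one hyperbolic plane fewer.

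By symmetry let $\chi\in I_V$. Apply the filtration of Step 1 to a product $\tau$ of $k$ universal families of auxiliary characters. Only the bottom layer survives, since these characters do not occur on the side of $H$. Thus every $\cS_{\cV,\cW}$ with $\dim\cV\le\dim\cW+1$ arises from codimension one by removing auxiliary characters from $G$ and specializing. The claim follows for these pairs. If $\dim\cV>\dim\cW+1$, then by the symmetric statement $\cS_{\cV,\cW}$ arises from the pair in Step 1 by removing auxiliary characters from $H$. This commutes with $\Res_\chi$, and the claim follows again.

Hence the sequences of Step 1 exist for all $\cV$ and $\cW$. They remain exact on specializing the auxiliary characters, because all terms are free over the corresponding rings. By induction they show that the Bernstein components of $\cS$ are finitely generated. Completion is therefore exact, and (F1) follows. In the same way, (F2) and (F3) reduce to the situation of Step 1.

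\textbf{Step 3.} Let $\Omega$ be the image of $C_c^\infty(P\bar P)$ in $r_Pr_{\bar P_H}\cS$. We have $PH\cap P\bar P=P\bar\sN_H$. So $\Omega$ maps onto the part of $r_{\bar P_H}C_c^\infty(\sN\backslash PH)$ supported on the big cell. This part is the image of the unit of second adjointness. Hence the $(i,j)$-component of $\Omega$ generates $B_i$.

On the other hand, $\Omega$ maps into the big cell part of $r_PC_c^\infty(G/\bar\sN)$. There the letter $j$ of $H$ occurs only together with the letter $sj$ of $G$. Since $sj\ne i$, the $(i,j)$-component of $\Omega$ lies in $\Res_iA_j$. This proves (F2).

\textbf{Step 4.} Let $d$ lie on one side and let $M_0=\C$. By (F1), each $e(w)M_d$ is free of rank one over $\cO$. In the two cases of (F3), exactly one of the two maps $\tau_k$ between $w$ and $s_kw$ is surjective, by (H2). The simple module of rank one supported on the source of that map occurs as a quotient, and the other does not. By (F1) we may assume that $s_k$ acts on the first letter.

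In the first case, apply Step 1 to a non-generic $\tau$ supported on two letters. The bottom layer vanishes, and the other layers vanish on our component. So the non-generic constituent of $\nu\rho\times\rho$ does not occur as a quotient. In the second case, Lemma \ref{points} says that the quotient is the constituent whose Jacquet module is the marked letter.
\end{proof}

If $m(\sigma,\sigma')=0$, then (F1) gives $M_d=0$ for all $d$, and Theorem \ref{main} holds. From now on we assume that $m(\sigma,\sigma')=1$.

\section{A Geometric Filtration}\label{geom}

Let $Y^\sharp$ be the space of pairs $(z,f)$, where $z$ is self-adjoint with $zU_i\subset U_{si}$, and $f\in\bigoplus_mU_m$. Thus $z=a+a^\dagger$ with $a\in Y$. Define
\[ \mu:Y^\sharp\to\bE^\sharp,\qquad\mu(z,f)=(z^2,\,f+zf). \]
For an equivariant map $q:Z\to\bE^\sharp$, put $\mathsf h(Z)=\Hom^*_\bG(q_!\C,\cL^\sharp)$. This is the equivariant Borel--Moore homology of the variety of points of $Z$ with a compatible flag. Let $M^\sharp_d$ be the completion of $\mathsf h(Y^\sharp)$. Clearly $M^\sharp_0=\C$.

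\begin{proposition}\label{filtg}
The modules $M^\sharp_d$ satisfy {\rm(F1)}, {\rm(F2)} and {\rm(F3)}. The space $\mathsf h(Y^\sharp)$ is spanned by classes of equivariant algebraic cycles.
\end{proposition}

\begin{proof}
We use induction on $|d|$. The module $\Res_i\mathsf h(Y^\sharp)$ is computed by the variety of triples $(z,f,l)$, where $l\subset U_i$ is a line with $z^2l=0$ and $f+zf\perp l$. We regard it over the space $\bE^\sharp$ of $l^\perp/l$. We fix $l$ and work with its stabilizer.

The closed part where $zl=0$ is a vector bundle over $Y^\sharp_{d-i}$. It contributes $A_i$.

On the open part, $l'=zl$ is a line of degree $j$ with $zl'=0$. At most one of $\la f,l\ra$ and $\la zf,l\ra$ can be non-zero, for reasons of degree. So the condition on $f$ is $f\perp l+l'$. Fix $l'$ also, and consider the vector space
\[ Y'=\{(z,f):\ zl\subset l',\ zl'=0,\ f\perp l+l'\}. \]
Let $u$ be the scalar by which $z$ maps $l$ to $l'$. Let $(z'',f'')\in Y^\sharp_{d-i-j}$ be the pair induced on $U''=(l+l')^\perp/(l+l')$. Choose a splitting, and let $p$ and $p'$ be the components of $z$ from $U''$ to $l$ and to $l'$.

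The image of $(z,f)$ in $\bE^\sharp_{d-i}$ is compatible with $l'$. It is determined by $\mu(z'',f'')$ and by two components along $l'$. The component of $z^2$ is $up+p'z''$. The component of $f+zf$, when there is one, is $f_{l'}$ or $uf_l+p'f''$. For $u\neq0$ these take arbitrary values, with affine spaces as fibres. So, up to an affine bundle, the open part is obtained from $\mathbb G_m\times Y^\sharp_{d-i-j}$ by parabolic induction along $l'$.

For an equivariant complex $K$, the natural map
\[ \Ind_j\Hom^*(K,\cL^\sharp)\longrightarrow\Hom^*(\Ind K,\cL^\sharp) \]
is an isomorphism. Indeed, both sides are cohomological functors, they agree for $K=\cL^\sharp$, and $\cL^\sharp$ generates the category by (K). The coordinate $u$ has weight $t'-t$. Hence the open part contributes $B_i$.

Both contributions are spanned by algebraic cycles, so they lie in even degrees. The long exact sequence therefore gives (F1). It also gives the last assertion, since cycles extend by closure.

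The variety $Y'$ is closed in the locus $zl'=0$ which defines $\Res_iA_j$. Its homology $\C[t,t']\otimes\mathsf h(Y^\sharp_{d-i-j})$ restricts onto that of $\{u\ne0\}$, which generates $B_i$. This proves (F2).

In (F3) we have $z=0$, and each $e(w)\mathsf h(Y^\sharp)$ is generated by a fundamental class. If $s_k$ is the sign change and the marked letter has negative exponent, then $\tau_k$ is restriction to a divisor which $Y^\sharp$ meets transversally. In the other cases, $\tau_k$ is the direct image along a closed embedding which becomes an isomorphism over $Y^\sharp$. So $\tau_k$ takes the fundamental class to the fundamental class.
\end{proof}

\section{Comparison of the Two Modules}\label{compare}

\begin{lemma}\label{algebra}
There are isomorphisms $R_d\cong R^\sharp_d$ compatible with $\cO$, the $e(w)$ and the functors $\Res_i$. They identify $M_d$ with $M^\sharp_d$ when $d$ lies on one side.
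\end{lemma}

\begin{proof}
It suffices to treat $d$ on one side. Iterating the isomorphisms $\Res_iM_d\cong\C[[t]]\otimes M_{d-i}$ identifies $M_d$ with $\bigoplus_w\cO$.

If $s_kw=w$ and $(w,k)$ is irreducible, then by (H2), $\tau_k$ acts as $\partial_k+bs_k=(1-b\beta_k)\partial_k+b$ with $b\in\cO$. Otherwise it acts as $bs_k$, where $b$ is a unit or a unit times $\beta_k$, and (H2) and (F3) decide which. So the image of $R_d$ is generated by the $\cO e(w)$ and by a prescribed list of operators $\partial_k$, $s_k$ and $\beta_ks_k$. The action is faithful, by (H1) and the linear independence of automorphisms.

The same argument gives the same algebra of operators for $R^\sharp_d$. The subalgebra $\C[[t]]\otimes R_{d-i}$ is matched by the choice of bases.
\end{proof}

\begin{definition}\label{param}
The \emph{exotic parameter} of $\pi$ is the orbit $O_V\subset\bE_V$ such that $\pi$ corresponds to $S_{O_V}$ under Lemma \ref{algebra}. We define $O_W$ from $\pi'$ likewise, and put $O=O_V\times O_W$.
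\end{definition}

A change of bases alters the isomorphism by an inner automorphism, so this is well defined. The multiplicity of $w$ in the Jacquet module of $\pi$ equals that of $\IC(O_V)$ in $\cL_w$. When $\kappa=0$, the summand of $\rho\rtimes\sigma$ with $g\neq0$ is the one which has multiplicity one with $\sigma'$.

\begin{lemma}\label{tf}
The modules $M_d$ and $M^\sharp_d$ are torsion free over $Z_d$, and their components $e(w)$ have rank one over $\cO$.
\end{lemma}

\begin{proof}
We use only (F1) and induction. The module $B_i$ is supported on the hyperplanes $t=\pm t_b$, where the letter in position $b$ is $si$ for the sign $+$ and $\theta si$ for the sign $-$. This gives the rank.

Let $T$ be the torsion submodule, and suppose that $\Res_iT\ne0$. Since $A_i$ is torsion free, $\Res_iT$ embeds in $B_i$. By (H1), $B_i$ is torsion free over $Z_{d-i}$. So the support of $T$ contains one of the above hyperplanes. Away from the root hyperplanes this support is $\fW$-stable. Hence it contains the hyperplane $t=t'$ in a word whose two first letters are $i$ and $j=si$. But $\Res_jT$ embeds in $B_j$, whose support does not contain this hyperplane because $sj\neq i$.
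\end{proof}

\begin{proposition}\label{unique}
We have $M_d\cong M^\sharp_d$ for all $d$.
\end{proposition}

\begin{proof}
We use induction on $|d|$, and write $M=M_d$ and $M'=M^\sharp_d$. By Lemma \ref{tf} and Galois descent, both are lattices in the simple module over $R_d\otimes{\rm Frac}(Z_d)$. We first show that they are proportional at every prime $(q)$ of $Z_d$ of height one.

If $q$ does not vanish on a root hyperplane, this is again Galois descent. Otherwise, we may suppose that $q$ involves only the variables of the side $V$. All the modules $B_j$ vanish at $(q)$. Fix a word $w'$ on the side $W$, and let $\cO'$ be the ring of its variables. Removing its letters by (F1), we see that $e(w')M$ and $e(w')M'$ are both isomorphic to $M_{d_V}\otimes\cO'$ at $(q)$. So they differ by an element of the fraction field of $Z_{d_V}\otimes\cO'$. The element $q$ is prime in this ring, so they differ by a power of $q$. The $\tau_k$ on the side $W$ which move $w'$ are invertible at $(q)$. Hence $M$ and $M'$ differ at $(q)$ by the same power.

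Since $Z_d$ is factorial, we may rescale so that $M$ and $M'$ agree at all primes of height one. The submodules $A_i$ and $A_i'$ are isomorphic by induction. So $A'_i=cA_i$ with $c$ in the fraction field of $\C[[t]]\otimes Z_{d-i}$. Also $B_i\cong B'_i$, so $A_i$ and $A'_i$ have the same colength at every prime of height one. Hence $c$ is a unit and $A_i=A'_i$. This holds for every letter and every choice of the sequences. Now (F2) gives $\Res_iM=\Res_iM'$ for all $i$, and so $M=M'$.
\end{proof}

With suitable signs in the pairing, the Fourier transform of $\mu_!\C$ is
\[ \cF=\int_Ye^{\Phi},\qquad\Phi=\tfrac12\tr(xa^\dagger a)-\tfrac12\tr(yaa^\dagger)+\la h,ag\ra. \]
This is a complex on $\bE$. We have proved that
\begin{equation}\label{mult}
m(\pi,\pi')=\dim\Hom\big(\Hom^*_\bG(\cF,\cL),\,S_O\big).
\end{equation}
At a fixed point of $\bE$, the critical set of $\Phi$ on $Y$ is exactly $N$.

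\section{A Lemma in Linear Algebra}\label{linear}

Fix $(x,g,y,h)$ with $N\ne\emptyset$. Everything below is symmetric in the two sides under $a\mapsto a^\dagger$. All maps and subspaces are graded. A \emph{segment} is an indecomposable graded $\C[x]$-module of finite dimension. Its \emph{end} is the real exponent of its highest degree.

\subsection{Coordinates}
Since $x$ is self-adjoint and the form is alternating, $\la x^rv,v\ra=0$ for all $v$ and $r$.

\begin{lemma}\label{halves}
The space $V$ is an orthogonal sum of spaces $\Delta\oplus\Delta^*$, where $\Delta$ and $\Delta^*$ are isotropic segments in duality. One can arrange that $V^+=\bigoplus\Delta$ contains $g$, or that it contains a given homogeneous vector.
\end{lemma}

\begin{proof}
Take a homogeneous $v$ with $x^{l-1}v\neq0$ and $l$ maximal, and a homogeneous $v'$ with $\la x^{l-1}v,v'\ra=1$. They generate a pair $\Delta\oplus\Delta^*$, which splits off. Suppose that the given vector has components in both $\Delta$ and $\Delta^*$. These segments have the same length, so there is a module map $Z$ from one to the other which is non-zero in that degree. The form $\la Zu,u'\ra$ on a cyclic module is symmetric. So $1+cZ$ is an isometry, and for suitable $c$ it removes one component.
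\end{proof}

Fix such decompositions with $g\in V^+$ and $h\in W^+$. A \emph{coordinate subspace} is one spanned by some of the homogeneous basis vectors of the segments. Projecting a point of $N$ to $W^+$ gives $a_0\in N$ with values in $W^+$. Then $N=a_0+N_0$, where $N_0=\{a\in Y:ya=ax\}$.

Let $X$ be the sum of $V$ and of the free module $\bigoplus_\rho\C[x]\epsilon_\rho$, with $\epsilon_\rho$ of degree $\nu^{1-\kappa}\rho$. Let $x$ act on $v\in V\subset X$ by $xv+\sum\la v,g_\rho\ra\epsilon_\rho$. The module $V$ is the quotient of $X$ by the free part. Extend each $a\in Y$ to $X$ by $a(x^r\epsilon_\rho)=y^rh_\rho$. Then $a\in N$ if and only if $a:X\to W$ is a module map. Elements of $N_0$, viewed as tangent vectors to $N$, act on $X$ through $V$. For homogeneous $e\in X$, the space $N_0e$ is stable under the endomorphisms of the module $W$. So it is a coordinate subspace.

A direct computation shows that $\Lambda_V$ is the conormal space to $O_V$ at $(x,g)$. It is also the space of alternating forms $\xi$ on $X$ which pair $X_{\nu^{1/2}\rho}$ with $X_{\nu^{1/2}\theta\rho}$ and satisfy $\xi(xu,u')=\xi(u,xu')$. Indeed, such a form is determined by its restriction to $V$ and by the functionals $\xi(\epsilon_\rho,\cdot)=\la v_\rho,\cdot\ra$ on $V$. These are subject only to the equation defining $\Lambda_V$. In these terms,
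\[ \mu_V(a)(u,u')=\la au,au'\ra. \]
Thus the normal space $T_V=\Lambda_V^*$ is spanned by classes $u\wedge u'$, with $xu\wedge u'=u\wedge xu'$. We say that a class is \emph{supported on} a submodule $V'\subset V$ if it is a sum of such classes with $u$ and $u'$ in the preimage of $V'$. A class supported on $0$ vanishes.

\subsection{The Rank Condition}
For a coordinate subspace $B\subset W_\rho$, put
\[ X(B)=\{u\in X_{\nu^{1/2}\rho}:\ au\in B\text{ for all }a\in N\}. \]
\begin{itemize}
\item[$({\rm R}_V)$] For all coordinate subspaces $B\subset W_\rho$ and $B'\subset W_{\theta\rho}$ and all $\xi\in\Lambda_V$, the rank of $\xi$ on $X(B)\times X(B')$ is at most the rank of $\la\ ,\ \ra$ on $B\times B'$.
\end{itemize}
Define $({\rm R}_W)$ symmetrically.

\begin{proposition}\label{key}
If $({\rm R}_V)$ and $({\rm R}_W)$ both hold, then $\mu_V$ and $\mu_W$ have dense image.
\end{proposition}

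\begin{proof}
Choose $a\in N$ at which the finitely many maps $X(B)\to B/(B\cap B'^\perp)$, and their analogues for $a^\dagger$, have maximal rank. Let $K_V\subset T_V$ be the annihilator of the image of $d\mu_V$ at $a$, and define $K_W$ likewise. We show that both vanish.

List the segments of $V$ and $W$ together, by non-decreasing end. We prove by induction that no non-zero class in $K_V$ or $K_W$ is supported on an initial part of the list. By symmetry, let the next segment $\Delta$ lie in $V$, with generator $\delta$. Let $V'$ be the sum of the earlier segments of $V$, and let $X'$ be its preimage in $X$. Let $W'$ be the sum of the segments of $W$ whose end is smaller than that of $\Delta$. Note that $N_0(V'\oplus\Delta)\subset W'$.

Let $\zeta\in K_V$ be supported on $V'\oplus\Delta$. We can write $\zeta=\delta\wedge\lambda+\zeta'$ with $\lambda\in X'$ and $\zeta'$ supported on $V'$. We must show that $\zeta=0$. Define submodules
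\[ K=\{u\in X':\ au\perp W'\},\qquad K'=W'\cap(aX')^\perp, \]
and let $\bar K$ be the image of $K$ in $V'$.

\textbf{Step 1.} An element of $N_0$ may vanish on the other segments and send $\delta$ to any vector of $W'$ of the right degree. Pairing $\zeta$ with these variations gives $\lambda\in K$.

\textbf{Step 2.} We claim that
\begin{equation}\label{psi}
\la a\delta,\psi\lambda\ra=0\quad\text{for every module map }\psi:\bar K\to K'\text{ of the same degree as }a.
\end{equation}
Extend $\psi$ to a linear map $V'\to K'$. Viewed on $X'$, the map $\psi x-y\psi$ vanishes on $K$ and on the free part. So there is a linear map $t_1:W\to K'$ which kills $W'^\perp$ and satisfies $t_1a=\psi x-y\psi$ on $X'$.

Put $t=t_1+t_1^\dagger$. The map $t_1^\dagger$ kills $K'^\perp\supset aX'+W'^\perp$. So $t$ is self-adjoint, has values in $W'$, kills all the $y^rh_\rho$, and satisfies $ta=\psi x-y\psi$ on $X'$.

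We extend $\psi$ to the remaining segments of $V$, with values in $W'$, so that this equation holds on all of $V$. This is done recursively along each segment. The last equation is automatic, because $W'$ vanishes in its degree. For $\dot a\in N_0$ we now have
\[ \tr(\dot a^\dagger ta)=\tr\big(\dot a^\dagger(\psi x-y\psi)\big)=0. \]
This says that the class of $(t,0)\in\bE_W$ lies in $K_W$. It is supported on $W'$, so it vanishes by induction. That is, $t=Zy-yZ$ for a skew-adjoint $Z$ with $Zh=0$.

It follows that $Z$ kills all the $y^rh_\rho$, and that $\psi-Za\in N_0$. The term $Za$ does not contribute to $d\mu_V$, because $Z$ is skew-adjoint. Hence $\zeta$ annihilates the form $\la\psi u,au'\ra+\la au,\psi u'\ra$. This form vanishes on $X'\times X'$, and $\psi\delta\in W'$ is orthogonal to $a\lambda$. This proves \eqref{psi}.

\textbf{Step 3.} Decompose $\bar K$ into segments. Accordingly, $\lambda$ is a sum of terms $x^ke$ with $e\in K$. In each term, either $e$ lies in the free part and $k=0$, or $e$ lifts a generator of a summand of $\bar K$ of some length $l$. In the first case put $l=0$.

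Let $B_0$ be the kernel of $y^l$ in the degree of $ae$. Then $N_0e\subset B_0\subset W'$. Apply \eqref{psi} to maps $\psi$ which vanish on the other summands. It shows that $\la y^ka\delta,\cdot\ra$ vanishes on $B_0\cap(aX')^\perp$. So on $B_0$ it agrees with $\la au',\cdot\ra$ for some $u'\in X'$. The vector $u=x^k\delta-u'$ satisfies
\begin{equation}\label{pair}
au\perp N_0e,\qquad ae\perp W'\supset N_0u.
\end{equation}
Also, $\delta\wedge x^ke=u\wedge e+u'\wedge e$.

\textbf{Step 4.} We show that $u\wedge e=0$. In the degrees of $ae$ and $au$, define the coordinate subspaces
\[ B=N_0e+(W^+\cap W'^\perp),\qquad B'=N_0u+B^\perp. \]
We have $ae\in(W^++N_0e)\cap W'^\perp\subset B$. We have $au\in W^++W'$, so $au\in B^\perp$ by \eqref{pair}. Hence $e\in X(B)$ and $u\in X(B')$.

The spaces $B/B'^\perp$ and $B'/B^\perp$ are dual, of some dimension $n$. The map $a$ induces maps
\[ X(B)\to B/B'^\perp,\qquad X(B')\to B'/B^\perp, \]
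which kill $e$ and $u$ by \eqref{pair}. When a linear map has maximal rank in an affine family, every variation sends its kernel into its image. The variations $N_0e$ and $N_0u$ span the two targets. So both maps are surjective.

Therefore $\mu_V(a)$ has rank $n$ on $X(B)\times X(B')$, with $e$ and $u$ in its two kernels. By $({\rm R}_V)$ this rank is maximal in $\Lambda_V$. The same principle gives $\xi(e,u)=0$ for all $\xi\in\Lambda_V$, that is, $u\wedge e=0$.

By Steps 3 and 4, $\zeta$ is supported on $V'$. So $\zeta=0$ by induction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

We prove the following more precise statement.

\begin{theorem}\label{three}
Suppose that $m(\sigma,\sigma')=1$. The following are equivalent.
\begin{itemize}
\item[(A)] $m(\pi,\pi')=1$.
\item[(B)] $N\neq\emptyset$, and $\mu_V$ and $\mu_W$ have dense image.
\item[(C)] $N\neq\emptyset$, and $({\rm R}_V)$ and $({\rm R}_W)$ hold.
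\end{itemize}
\end{theorem}

Proposition \ref{key} says that (C) implies (B). We prove the other two implications.

\subsection{A Criterion on Stalks}
Let $p=(x,g,y,h)\in O$. The stalk $\cF_p$ is the exponential integral of a polynomial $\Phi_p$ of degree at most two. It vanishes if $N=\emptyset$. Otherwise, write $Y=N\times Y_1$, where $Y_1$ is a complement to $N_0$. Since $\Phi_p(a_0)=0$, the function $\Phi_p$ is a non-degenerate quadratic form on $Y_1$. So $\cF_p$ is spanned by one class $c$, whose weight equals its degree.

The torus which acts by weight $1$ on $V^+$ and by weight $-1$ on the dual segments preserves the quadratic part of $\Phi_p$. It has no fixed vectors in $Y$. So $\dim Y_1$ is even.

Choose a smooth equivariant partial compactification of $Y^\sharp$ which is proper over $\bE^\sharp$, with boundary a divisor with normal crossings. Take the Fourier transforms of the direct images of the constant sheaves on this variety, on the boundary, and on the normalization of the boundary. Call them $\bar\cF$, $\cF_\partial$ and $\cF_1$. There is a triangle $\cF\to\bar\cF\to\cF_\partial$. The complexes $\bar\cF$ and $\cF_1$ are pure of weight $0$. The complex $\cF_\partial$ and the cone of $\cF_\partial\to\cF_1$ have weights $\le0$.

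For a pure equivariant complex $K$, let $K^O\subset K_p$ be the stalk of the sum of its summands which are shifts of $\IC(O)$. It is the image of the cohomology with supports in $O$. So it is functorial and pure. We have $\cL^O=S_O$.

\begin{lemma}\label{stalk}
We have $m(\pi,\pi')=1$ if and only if $N\neq\emptyset$ and the image of $c$ in $\bar\cF_p$ lies in $\bar\cF^O$.
\end{lemma}

\begin{proof}
The map $\Hom^*_\bG(\bar\cF,\cL)\to\Hom^*_\bG(\cF,\cL)$ is surjective, by Proposition \ref{filtg} and closure of cycles. By (K), evaluation identifies $\bar\cF^O$ with $\Hom(\Hom^*_\bG(\bar\cF,\cL),S_O)$. So by \eqref{mult}, $m(\pi,\pi')$ is the dimension of the subspace of $\bar\cF^O$ killed by all morphisms $\bar\cF\to\cL[k]$ which vanish on $\cF$.

This subspace contains every element of $\bar\cF^O$ which comes from $\cF_p$. Conversely, it is killed by $\bar\cF\to\cF_1$. For reasons of weight, it is then killed by $\bar\cF\to\cF_\partial$, so it comes from $\cF_p$. Finally, $\cF_p\to\bar\cF_p$ is injective for reasons of weight.
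\end{proof}

\subsection{Proof that (B) implies (A)}
By Lemma \ref{stalk}, it suffices to show that a morphism $\cF\to\IC(O')[k]$ with $O'\ne O$ kills $c$. By symmetry, suppose that $O'_V\neq O_V$. Let $S\subset\bE_V$ be a complement to the tangent space of $O_V$. Thus $S^*=\Lambda_V$. Put $n=\dim S$.

For $v\in S$ near $0$, complete the square in the variables $Y_1$ in $\Phi_{p+v}$. The result is a non-degenerate quadratic form on $Y_1$ plus a function
\[ \Phi'(v,a)=\la v,\mu_V(a)\ra+O(v^2),\qquad a\in N. \]
Let $\mathbb G_m$ act on $\bE$ by scaling $x$, $y$ and $h$. This scales $\Phi$, and it preserves the finitely many orbits. Pull back our morphism along $(v,t)\mapsto t^{-1}\cdot(p+tv)$ and integrate over $Y_1$. Since $\dim Y_1$ is even, this integral is a shifted local system of rank one which depends only on $tv$. On the locus $t\neq0$, we obtain morphisms
\[ \int_Ne^{\Phi'(tv,a)/t}\longrightarrow(tv)^*\cP[k'], \]
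one for each basis vector of the stalk of $\IC(O'_W)$. Here $\cP$ is the restriction of $\IC(O'_V)$ to the slice, twisted by a local system and shifted to be perverse. Its stalk $\cP_0$ lies in negative degrees.

The left side extends across $t=0$, where it becomes a shift of the Fourier transform of $(\mu_V)_!\C$. Taking nearby cycles and inverting the Fourier transform, we get a morphism
\[ (\mu_V)_!\C\longrightarrow\widehat\cP[k''] \]
with $\widehat\cP$ perverse on $\Lambda_V$. The left side of the previous display is constant along $v=0$. So the image of $c$ in $\cP_0$ is the image of the top class of $H^*_c(N)$ under
\[ H^*_c(N)\longrightarrow H^*_c(\Lambda_V,\widehat\cP[n])\longrightarrow H^*(\cP_0). \]

The top class is the class of any point $a\in N$. By (B), we may choose $a$ so that $\widehat\cP$ is lisse near $\mu_V(a)$. The cohomology of $\widehat\cP[n]$ with supports in this point lies in degree $0$. Since $H^0(\cP_0)=0$, the image of $c$ vanishes. \qed

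\subsection{Proof that (A) implies (C)}
Assume (A). Then $N\neq\emptyset$ by Lemma \ref{stalk}. By symmetry, suppose that $({\rm R}_V)$ fails for $B$ and $B'$, and let $n$ be the rank of $\la\ ,\ \ra$ on $B\times B'$. There are subspaces $D\subset X(B)$ and $D'\subset X(B')$ of dimension $n+1$, and a form $\xi\in\Lambda_V$ which pairs them perfectly.

\textbf{Step 1.} We realize $D\otimes D'$ as a family of parameters. For $\zeta=\sum e\otimes u\in D\otimes D'$, put
\[ \Phi_\zeta(a)=\Phi_p(a)+\sum\la ae,au\ra,\qquad a\in Y. \]
The second term has the form $\frac12\tr(x_1a^\dagger a)+\sum\la y^rh_\rho,av_{r,\rho}\ra$, where $x_1$ and the $v_{r,\rho}\in V$ are linear in $\zeta$. Put $x'=x+x_1$. The $y^rh_\rho$ span an isotropic space. So translating $a$ by $\la\cdot,v\ra y^rh_\rho$ adds
\[ \la y^rh_\rho,ax'v\ra-\la y^{r+1}h_\rho,av\ra \]
to $\Phi_\zeta$. By such translations we get $\int_Ye^{\Phi_\zeta}\cong\gamma^*\cF$, where
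\[ \gamma:D\otimes D'\to\bE,\qquad\gamma(\zeta)=\Big(x',\ g+\sum x'^{\,r}v_{r,\rho},\ y,\ h\Big). \]
The conormal vector $\xi$ pulls back under $d\gamma_0$ to the functional $e\otimes u\mapsto\xi(e,u)$.

\textbf{Step 2.} We construct a family of Lagrangians. Put $B_1=B\cap B'^\perp$, which has codimension $n$ in $B$. For $e\in D$ and $\lambda\in B_1$, the affine functions
\[ \la ae,w\ra\quad(w\perp B),\qquad\qquad\la au,\lambda\ra\quad(u\in D') \]
vanish on $N$. So they are linear forms on $Y_1$. We claim that they span an isotropic space for the dual of $\Phi_p$.

Apply Lemma \ref{halves} to the image of $e$ in $V$. The forms of the first kind all have the same non-zero weight for the resulting torus, so they are mutually orthogonal. The same argument with $\lambda\in W$ handles the forms of the second kind. For the mixed terms, use the torus of the fixed decomposition of $W$, with one factor for each pair of segments. Since $B$ is a coordinate subspace, no weight of $\lambda\in B$ is opposite to a weight of $w\in B^\perp$. This proves the claim.

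So these forms vanish on some Lagrangian subspace $L\subset Y_1$. Let $T=\mathbb P(D)\times\mathbb P(B_1)$. If $B_1=0$, let $T=\mathbb P(D)$ and $\lambda=0$. Choose a smooth projective $\widetilde T$, generically finite over $T$, which carries a family of such $L$.

Let $\mathbf L\to\widetilde T$ be the affine bundle with fibres $N\times L$. On $\mathbf L$ we have $ae\in B$, which defines a section of the bundle $\Hom(\C e,B/\C\lambda)$. This bundle has rank $r=\dim T$. Its top Chern class on $T$ is $\sum_{i+j=r}h_1^ih_2^j$, where $h_1,h_2$ are the hyperplane classes and $h_2=0$ if $B_1=0$. This is the class of a point.

\textbf{Step 3.} Let $\mathbf D\to\widetilde T$ be the vector bundle with fibres $e\otimes D'$. The natural map $q:\mathbf D\to D\otimes D'$ is proper. On the zero locus of our section, we have $\Phi_p(a)=0$ and $\la ae,au\ra=0$ for all $u\in D'$. So $\Phi_\zeta$ vanishes there for $\zeta\in e\otimes D'$.

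Restrict the integral to this zero locus, and integrate against the localized top Chern class. We obtain a morphism, defined over a finite field,
\[ \varphi:\gamma^*\cF\longrightarrow q_*\C[-2b](-b),\qquad b=\dim N+\dim L-r. \]
The class $c$ restricts to a generator of the top cohomology with compact supports of each fibre $N\times L$. Hence $\varphi(c)$ is a non-zero multiple of the top Chern class in $H^{2r}(\widetilde T)$. In particular, $\varphi(c)\ne0$.

\textbf{Step 4.} The target of $\varphi$ is pure of weight $0$, and $\gamma^*\cF_\partial$ has weights $\le0$. By \cite[5.1.15]{bbd}, $\varphi$ extends geometrically to $\gamma^*\bar\cF$. By Lemma \ref{stalk}, $\varphi(c)$ is therefore the restriction to $\widetilde T$ of a class with supports in $(\gamma q)^{-1}(O)$, defined on a neighbourhood of $\widetilde T$ in $\mathbf D$.

Choose a function $f$ near $p$ which vanishes on $O$ and has $df_p=\xi$. Since $\xi(e,D')\ne0$ for every $e\ne0$, the function $f\gamma q$ is a submersion along $\widetilde T$. So our class has supports in a smooth principal divisor containing $\widetilde T$. The normal bundle of this divisor is trivial, so the restriction of the class to it is zero. Thus $\varphi(c)=0$, a contradiction.

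This completes the proof of Theorems \ref{three} and \ref{main}. \qed

\section{Proof of Theorem \ref{gl}}\label{pfgl}

Take $E=F$. Let $\cV$ be split of dimension $2n+2$, and let $\cW$ have dimension $2n+1$. For general $b\in\C$, put
\[ \tau=\nu^bQ(\mathfrak m),\qquad\tau'=\nu^bQ(\mathfrak n),\qquad\pi=\tau\rtimes1,\qquad\pi'=\tau'\rtimes1. \]
The cuspidal lines involved are disjoint from their duals. So $\pi$ and $\pi'$ are irreducible, and no marked letter occurs. Also $m(\sigma,\sigma')=1$.

\begin{lemma}
We have $m(\pi,\pi')=\dim\Hom_{\GL_n(F)}(Q(\mathfrak m),Q(\mathfrak n))$.
\end{lemma}

\begin{proof}
Irreducible representations of orthogonal groups are self-dual. So $m(\pi,\pi')$ is the dimension of $H_0(H,\pi\otimes\pi')$. Filter $\pi\otimes\pi'$ by the $H$-orbits on pairs $(\cX,\cX')$ of maximal isotropic subspaces of $\cV$ and $\cW$.

The pairs with $\cX\cap\cX'=0$ form one open orbit, with stabilizer $\GL_n$. The modulus characters cancel, and this orbit contributes $H_*(\GL_n,\tau\otimes\tau'^\vee)$.

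Suppose that $\mathcal D=\cX\cap\cX'\ne0$. The stabilizer contains $\GL(\mathcal D)$, and it contains the unipotent radical of the stabilizer of $\mathcal D$ in $H$. This radical maps onto $\Hom(\cX/\mathcal D,\mathcal D)\times\Hom(\cX'/\mathcal D,\mathcal D)$. So the homology is computed from Jacquet modules of $\tau$ and $\tau'$. The centre of $\GL(\mathcal D)$ acts on them through finitely many fixed generalized characters, multiplied by $\nu^{2b}$. For general $b$ these are non-trivial, and the homology vanishes in all degrees.
\end{proof}

Let $M(\mathfrak m)$ be the sum of the segments of $\nu^b\mathfrak m$, viewed as a $\C[x]$-module. Words in the letters of $\tau$ have the same multiplicities in the Jacquet modules of $\pi$ and of $\tau$. By the geometric description of the irreducible representations of general linear groups \cite[Chapter 8]{cg}, the parameter of $\pi$ is therefore $M(\mathfrak m)\oplus M(\mathfrak m)^*$. The same holds for $\pi'$. It remains to show that $({\rm R}_V)$ holds if and only if $\mathfrak n$ separates $\mathfrak m$. We drop the twist $\nu^b$.

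A pair $(B,B')$ amounts to two sets $\mathcal B$ and $\mathcal B'$ of members of $\mathfrak n$ which contain $\rho$. The rank of $\la\ ,\ \ra$ on $B\times B'$ is $|\mathcal B\cap\mathcal B'|$. A segment $\Delta\ni\nu^{1/2}\rho$ has a non-zero map of the degree of $a$ to a segment $\Gamma\ni\rho$ exactly when $\Gamma<\Delta$. Hence:
\begin{itemize}
\item $X(B)$ is spanned by the $\Delta\ni\nu^{1/2}\rho$ such that $\mathcal B$ contains every $\Gamma\ni\rho$ with $\Gamma<\Delta$;
\item $X(B')$ is spanned by the duals of the $\Delta'\ni\nu^{-1/2}\rho$ such that $\mathcal B'$ contains every $\Gamma\ni\rho$ with $\Delta'<\Gamma$.
\end{itemize}
The matrix of a general $\xi\in\Lambda_V$ has independent entries at the pairs with $\Delta'<\Delta$, and zeros elsewhere. Its rank is the largest size of a matching by such pairs.

So $({\rm R}_V)$ says that every matching of size $k$ has $k\le|\mathcal B\cap\mathcal B'|$, for the smallest $\mathcal B$ and $\mathcal B'$ which allow it. This is Definition \ref{sep}. Theorem \ref{gl} now follows from Theorem \ref{three}. \qed

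\end{document}
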